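\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal X}
\newcommand{\Aff}{\mathbb A^1}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\ep}{\varepsilon}
\newcommand{\sw}{\mathrm{sw}}

\begin{document}
\title[An order formula at odd primes]{An order formula at odd primes and strongly $p$-embedded subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and let $G$ be a finite group with a non-cyclic Sylow $p$-subgroup $P$. If the elements of order $p$ have soluble centralizers, we show that the Brauer--Wielandt formula gives $|G|$ up to a factor bounded in terms of $|P|$. We also bound, in terms of $|P|$ alone, the index of a soluble strongly $p$-embedded subgroup and, when $P$ is a trivial intersection subgroup, the number of Sylow $p$-subgroups. The classification of the finite simple groups is not used.
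\end{abstract}
\maketitle

\section{Introduction}

Two involutions generate a dihedral group, and for this reason the order of a finite group can often be read from its $2$-local subgroups. The theorem of Brauer and Fowler \cite{BF} and the order formulas of Brauer and Thompson depend on this fact. So does the work of Suzuki \cite{Su} and Bender \cite{Be} on groups with a strongly $2$-embedded subgroup. Two elements of odd order obey no such restriction.

The difference is felt in the programme of Meierfrankenfeld, Stellmacher and Stroth \cite{MSS}. There a subgroup $H$ of $G$ is assembled from $p$-local subgroups, and one has to prove that $H=G$. The alternative to be excluded is that $H$ is \emph{strongly $p$-embedded}: $H<G$, $p$ divides $|H|$, and $H\cap H^g$ is a $p'$-group for all $g\notin H$. For odd $p$ this is done by returning to involutions. Parker and Stroth \cite{PS1} do so under a hypothesis on the simple sections of the $2$-local subgroups. In their identification of $\mathrm F_4(2)$ from a $3$-centralizer \cite{PS2}, they determine two involution centralizers before they can bound the group. Here we obtain $|G|$, up to a bounded factor, from the odd prime alone.

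Let $E$ be elementary abelian of order $p^2$, and let $E_0,\dots,E_p$ be its subgroups of order $p$. If $E$ acts on a $p'$-group $V$, the Brauer--Wielandt formula \cite{Wi} says that $|V|=\prod_i|C_V(E_i)|/|C_V(E)|^p$. We are concerned with the case where $E$ lies inside the group on which it acts.

\begin{definition}
Let $p$ be an odd prime. A finite group $G$ is a \emph{$(p,n)$-group} provided that
\begin{enumerate}
\item its Sylow $p$-subgroups are non-cyclic of order at most $n$; and
\item for each $p$-local subgroup $N$, the group $O^{p'}(N)$ has a soluble subgroup of index at most $n$.
\end{enumerate}
For such a group we set
$$w(G)=\max_E\ \frac{|C_G(E_0)|\cdots|C_G(E_p)|}{|C_G(E)|^p},$$
where $E$ runs through the elementary abelian subgroups of order $p^2$.
\end{definition}

No bound is placed on the orders of the centralizers.

\begin{theorem}\label{MT}
There is a function $c$ such that every $(p,n)$-group $G$ satisfies
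$$|G|\le c(n)\,w(G).$$
If $G$ has a non-cyclic Sylow $p$-subgroup $P$, with $p$ odd, and every element of order $p$ has soluble centralizer, then
$$c(|P|)^{-1}\,w(G)\le |G|\le c(|P|)\,w(G).$$
\end{theorem}

Because the constant does not depend on the centralizers, the theorem yields finiteness versions, at odd primes, of the theorems of Bender and Suzuki.

\begin{theorem}\label{strong}
Let $p$ be odd and let $G$ have a non-cyclic Sylow $p$-subgroup $P$.
\begin{enumerate}
\item If $H$ is strongly $p$-embedded in $G$ and $O^{p'}(H)$ has a soluble subgroup of index $m$, then $|G:H|$ is bounded in terms of $|P|$ and $m$.
\item If distinct conjugates of $P$ intersect trivially, then their number is bounded in terms of $|P|$.
\end{enumerate}
Hence, for given $P$, only finitely many simple groups have a soluble strongly $p$-embedded subgroup or satisfy the hypothesis of {\rm(ii)}.
\end{theorem}

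\begin{corollary}\label{Ngp}
Let $p$ be odd and let $P$ be a non-cyclic $p$-group with no maximal elementary abelian subgroup of order $p^2$. Only finitely many groups $G$ with Sylow $p$-subgroup $P$ have $O_{p'}(G)=1$ and soluble centralizers of all elements of order $p$.
\end{corollary}

Take $p=3$ and $G=\mathrm{PSL}_3(r)$ with $r\equiv4,7\pmod 9$. Then $|P|=9$, the centralizers are soluble of order $(r-1)^2$, and $w(G)=(r-1)^8/9^3$. This illustrates Theorem~\ref{MT} and shows that the condition on $P$ in Corollary~\ref{Ngp} cannot be dropped. At the other extreme, a group of local characteristic $p$ has $p$-local subgroups of order bounded in terms of $|P|$. So Theorem~\ref{MT} bounds its order when $P$ is non-cyclic.

With the classification, the groups in Theorem~\ref{strong} can be listed \cite[Section~7.6]{GLS}. The point of our results is that they are independent of it. The Brauer--Fowler theorems for elements of odd order in \cite{Ha,DES} use the classification. Earlier results which avoid it have special hypotheses, such as a self-centralizing subgroup of order $3$ \cite{FT} or, for trivial intersection Sylow subgroups, a quadratic module \cite{Ho}. We do not obtain a full analogue of Bender's theorem: the groups are bounded but not identified, $c$ is not explicit, and we have not been able to remove the solubility assumption.

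The proof counts $G$-covers of the projective line by means of their reduction modulo $p$. The use of bad reduction to bring out the $p$-local structure of a group is due to Raynaud \cite{Ra2,Ra3}, as is the notion of a tail; see also Wewers \cite{We}. Pries \cite{Pr} deforms a cover until it degenerates in order to find covers of smaller conductor, and Lemma~\ref{break} follows this idea. Lemma~\ref{balance} is a weighted form of Raynaud's vanishing cycles formula and of the local Riemann--Hurwitz formula of \cite{CTT}; compare \cite{Te}.

Section~2 contains background on groups, local fields and curves. In Section~3 we show that the ramification of a cover is shared between its tails and certain defects. A defect can occur only at a non-cyclic elementary abelian subgroup, and this is where $w(G)$ enters. In Section~4 we estimate the number of covers in terms of the numbers of tails. In Section~5 we combine many copies of one tail into a single cover, which we then deform so that a defect is unavoidable. The resulting inequality bounds the numbers of tails. In Section~6 we compare this bound with the number of covers in characteristic $0$.

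Throughout, $G$ is a $(p,n)$-group. \emph{Bounded} means bounded in terms of $n$ and of any other parameters named in the statement. The letter $C$ denotes a bounded positive number, which may change from line to line. A \emph{cover} is finite and \'etale, and a \emph{$G$-cover} is a $G$-torsor, not necessarily connected. The \emph{mass} of a groupoid is $\sum 1/|\mathrm{Aut}(x)|$, summed over its isomorphism classes. Euler characteristics of affine curves are those of the open curves.

\section{Preliminaries}

\subsection*{Weights}
Call a normal $p'$-subgroup $V$ of a group $H$ \emph{mild} if every non-abelian chief factor of $H$ in $V$ is centralized by $O^{p'}(H)$.

\begin{lemma}\label{mild}
Suppose that $|N|_p\le n$ and that $O^{p'}(N)$ has a soluble subgroup of index at most $n$. Then $N$ has a characteristic mild subgroup of bounded index which contains every soluble normal $p'$-subgroup.
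\end{lemma}

\begin{proof}
Let $S$ be the soluble radical of $N_0=O^{p'}(N)$, and put $N_1=C_N(N_0/S)$. Then $|N:N_1|$ is bounded and $N_1\cap N_0=S$, so $N_1$ is $p$-soluble. By the Hall--Higman lemma, $V=O_{p'}(N_1)$ has bounded index. It is mild because $[V,N_0]\le S$. Finally, every soluble normal subgroup of $N$ lies in $N_1$.
\end{proof}

For a $p$-subgroup $A\ne1$ of $G$, write $\theta(A)$ for this subgroup of $N_G(A)$. It centralizes $A$, and it equals $O_{p'}(C_G(A))$ when $C_G(A)$ is soluble.

Let $f$ be a real function on the $p$-subgroups of a group, constant on conjugacy classes. For $p$-subgroups $A\le S$, say that $f$ is \emph{additive on $[A,S]$} if there is a function $\rho:S\to\mathbb R$ such that
$$|A'|f(A')=\sum_{g\in A'}\rho(g)\qquad\text{whenever }A\le A'\le S.$$
We call $f$ a \emph{weight} if it is additive on $[A,S]$ whenever $1\ne A\trianglelefteq S$. This puts no condition on $f(1)$. So the function $\mathbf 1$, with value $1$ at the trivial subgroup and $0$ elsewhere, is a weight.

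If $V$ is mild in $H$, then $f_V(A)=\log|C_V(A)|$ is a weight on $H$ which is additive on every $[1,S]$. Indeed, $f_V$ is a sum over chief factors. An abelian factor contributes a multiple of the average of its Brauer character, and a non-abelian factor contributes a constant.

\begin{lemma}\label{beta}
Let $f$ be a weight and let $Z$ be elementary abelian of order at least $p^2$. There is a number $\beta_Z$ such that $f$ becomes additive on $[1,Z]$ when $f(1)$ is replaced by $\beta_Z$. For every $E\le Z$ of order $p^2$,
$$\beta_Z=\beta_E=\sum_i f(E_i)-pf(E).$$
\end{lemma}

\begin{proof}
For $A\le Z$ put $f'(A)=f(Z)+\sum_M(f(M)-f(Z))$, summed over the maximal subgroups $M$ of $Z$ which contain $A$. The indicator function of $A\le M$ is the average over $A$ of a linear character, so $f'$ is additive on $[1,Z]$. If $A\neq1$, expanding the function $\rho$ for $[A,Z]$ in characters gives $f'(A)=f(A)$. Take $\beta_Z=f'(1)$. The formula follows by summing over the subgroups $E_i$.
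\end{proof}

If $|Z|\le p$, we put $\beta_Z=f(1)$.

\begin{lemma}\label{weight}
There is a weight $\omega$ on $G$ such that $\omega(A)-\log|C_G(A)|$ is bounded for $A\ne1$, and $\omega(1)=\max_E\beta_E$. In particular, $\omega(1)-\log w(G)$ is bounded.
\end{lemma}

\begin{proof}
Weights are the solutions of a homogeneous linear system, with one unknown for each class of non-trivial $p$-subgroups. For given $n$ only finitely many systems arise. If $1\ne A\trianglelefteq S$, then on $[A,S]$ the function $\log|C_G(\cdot)|$ is within bounded distance of $f_{\theta(A)}$. So it satisfies the system up to a bounded error, and is therefore within bounded distance of a solution. The value at $1$ may be chosen freely.
\end{proof}

We fix $\omega$ from now on.

\subsection*{Local fields}
Our reference for ramification theory is \cite{Se}. Let $k$ be algebraically closed of characteristic $p$. Let $\Gamma$ be the absolute Galois group of $k((1/z))$, with upper ramification groups $\Gamma^r$ for $r>0$. Consider a homomorphism $L:\Gamma\to G$ with image $I$, and put $Q=O_p(I)$. The \emph{type} $\lambda$ of $L$ is the $G$-class of its restriction to the wild inertia group. Put $\lambda^r=L(\Gamma^r)$ and
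$$\sw_f(\lambda)=\int_0^\infty\bigl(f(1)-f(\lambda^r)\bigr)dr,\qquad s(\lambda)=\int_0^\infty\Bigl(1-\frac1{|\lambda^r|}\Bigr)dr.$$
Then $\sigma(\lambda)=\sw_{\mathbf 1}(\lambda)$ is the last break, and $\sigma/2\le s\le\sigma$. The breaks are those of an extension whose group $I/O_{p'}(I)$ has bounded order. So there is a bounded integer $\Delta$ such that $\Delta\sigma$ and $\Delta s$ are always integers.

Suppose that $Q\ne1$. The \emph{top group} $Z=\lambda^{\sigma(\lambda)}$ is elementary abelian and central in $Q$. The homomorphisms which agree with $L$ modulo $Z$ are its twists by cocycles with values in $Z$. Put $m=|G|_{p'}$, so that $\Gamma$ acts on $Z$ through its action on $z^{1/m}$. Let $J$ be the set of positive $\alpha\in\frac1m\mathbb Z$ with $p\nmid m\alpha$. By Artin--Schreier theory, each class in $H^1(\Gamma,Z)$ has a unique \emph{normal form}
$$\sum_{\alpha\in J}a_\alpha z^\alpha,\qquad a_\alpha\in Z\otimes k,$$
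a finite sum of $\Gamma$-invariant terms. The class maps $\Gamma^r$ onto the least subgroup $Z'$ such that $a_\alpha\in Z'\otimes k$ for all $\alpha\ge r$. There is a non-zero invariant term with $\alpha\in J$ and $\alpha\le1$: take one with $0<\alpha\le1$ and apply the inverse of Frobenius as often as necessary.

We call $\lambda$ \emph{reduced} if $\lambda^r\le Z$ for all $r>1$.

\begin{lemma}\label{lift}
There is a bounded $\sigma_0$ such that, if $\lambda$ is reduced, then $L$ agrees modulo $Z$ with a homomorphism $L_0:\Gamma\to I$ whose breaks are at most $\sigma_0$.
\end{lemma}

\begin{proof}
As $I$ is a fibre product of $I/Z$ and $I/O_{p'}(I)$, we may suppose that $O_{p'}(I)=1$. The extension $F$ with group $I/Z$ then has bounded degree and different. So it has an element of trace $1$ with a pole of bounded order. Averaging against this element writes the $2$-cocycle of $I\to I/Z$ as $\partial b$, where $b$ is a cochain with values in $Z\otimes F$. Let $\wp$ be Frobenius minus the identity. Then $\wp b$ is a cocycle, and averaging again gives $\wp b=\partial a$, where $a$ has a pole of bounded order. If $\wp y=a$, the cochain $\gamma\mapsto\gamma y-y-b(\gamma)$ has values in $Z$ and defines a lift $L_0$. This lift factors through $F(y)$, which has bounded breaks.
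\end{proof}

If $g\ne1$ is a $p$-element acting on $k[[y]]$, write $gy=y(1+c_gy^{j}+\cdots)$ with $c_g\ne0$.

\begin{lemma}\label{norm}
Let a $p$-group $Q$ act faithfully on $k[[y]]$, and let $N\trianglelefteq Q$. With respect to the uniformizer $y'=\prod_{h\in N}hy$ of $k[[y]]^N$, we have $c_{gN}=\prod_{h\in N}c_{gh}$ for $g\in Q\setminus N$.
\end{lemma}

\begin{proof}
Write $\prod_h(x-hy)=\sum b_ix^i$. Then $\prod_h(y-ghy)=\sum(gb_i-b_i)y^i$. Every $gb_i-b_i$ is divisible by $gy'-y'$, so the leading term comes from $b_0=(-1)^{|N|}y'$.
\end{proof}

Let $K\supseteq k$ be an algebraically closed valued field, with valuation ring $R\supseteq k$, and put $\zeta=z^{1/m}$. A torsor under a $p$-group over $K((1/\zeta))$ is \emph{integral} if it comes from $R((1/\zeta))$. Normal forms exist over $R$, so the map from $H^1(R((1/\zeta)),\mathbb Z/p)$ to $H^1(K((1/\zeta)),\mathbb Z/p)$ is injective. Hence the Galois group of $K((1/\zeta))$ maps onto every finite $p$-quotient of the fundamental group of $R((1/\zeta))$. It follows that isomorphisms between integral torsors are integral. In particular, if two integral torsors differ by a central elementary abelian twist, then the normal form of the twist has coefficients in $R$.

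\begin{lemma}\label{translate}
Let $L'$ be a connected torsor under a $p$-group over $k((1/\zeta))$ whose field $F$ is Galois over $k((1/z))$. Suppose that its translate $L'(z+b)$ is integral for some $b\in K\setminus R$. Then the breaks of $F/k((1/z))$ are at most $1$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the algebraic closure of $k(b)$. The torsor $L'(z+b)$ is defined over $k[b]((1/\zeta))$, and the places of $\Omega/k$ over $b=\infty$ are conjugate. So it is integral, after extending the valued field, at every place.

Any such torsor is isomorphic to one defined over $k$. For, by induction, this holds modulo a central subgroup of order $p$. The quotient lifts over $k$ because $\mathrm{cd}_p\,\Gamma\le1$. Our torsor differs from this lift by a normal form whose coefficients are integral at every place, and so lie in $k$.

Applying an automorphism $b\mapsto b+a$ of $\Omega$, we deduce that $L'(z+a)\cong L'$ for all $a\in k$. So, for each power $q$ of $p$, the field $F$ is Galois over $k((1/(z^q-z)))$. Its degree is $qd$, where $d=[F:k((1/z))]$. Suppose that $F/k((1/z))$ has last break $\sigma'>1$. Then the larger extension has last break $1+(\sigma'-1)/q$. Choose an irreducible character which is non-trivial on the last ramification group. Its degree $e$ is at most $\sqrt{qd}$. Its Swan conductor is an integer, so $e(\sigma'-1)\ge q$. This is false for large $q$.
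\end{proof}

\subsection*{Covers}
We use the Katz--Gabber theorem \cite{Ka}: every finite Galois extension of $k((1/z))$ is the completion at $\infty$ of a Galois cover of $\mathbb G_m$ which has the same group and is tame at $0$.

\begin{lemma}\label{finite}
Let $B$ be a finite subset of $\PP$ over an algebraically closed field. For $b\in B$, let $F_b$ be a Galois extension of the local field at $b$, with degree and breaks at most $d$. The number of covers of $\PP\setminus B$ of degree at most $d$ which become tame over each $F_b$ is bounded in terms of $d$ and $|B|$. It is unchanged by algebraically closed extension of the ground field.
\end{lemma}

\begin{proof}
These covers become tame over the compositum of the Katz--Gabber covers of the $F_b$, or are already tame in characteristic $0$. That curve has bounded degree and genus and a bounded number of punctures. Its tame fundamental group has a bounded number of generators and is invariant under such extensions \cite[XIII]{SGA}.
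\end{proof}

A \emph{datum} $\X$ consists of a finite non-empty set $B\subset\PP$ and a type $\lambda_b$ at each $b\in B$. In characteristic $0$ all the types are trivial. A \emph{cover of $\X$} is a $G$-cover of $X=\PP\setminus B$ with these types, and $\#\X$ is the mass of all such covers. Put
$$e(\X,f)=(|B|-2)f(1)+\sum_{b\in B}\sw_f(\lambda_b),$$
$$\mu(\X)=e(\X,\mathbf 1),\qquad \nu(\X)=\#\X\cdot\exp(-e(\X,\omega)).$$
When $B=\{\infty\}$ we write $\lambda$ for $\X$, and $\ep(\lambda)$ for $\mu(\lambda)=\sigma(\lambda)-1$. We call $\lambda$ a \emph{tail type} if $\#\lambda>0$ and $s(\lambda)>1$. Then $\ep(\lambda)\ge1/\Delta$.

From now on, $K$ is the completed algebraic closure of a complete discretely valued field with residue field $k$. We use the following standard facts on analytic curves; see \cite{ABBR,Ber,Ra2}.

\begin{enumerate}
\item[(A)] A smooth affine $K$-curve $Y$ whose components have negative Euler characteristic has a canonical skeleton, the dual graph of its stable marked reduction. A vertex $v$ carries a smooth affine $k$-curve $Y_v$ with $\chi(Y_v)<0$, whose punctures correspond to the edges at $v$. We have $\chi(Y)=\sum\chi(Y_v)$. Finite edges correspond to open annuli and rays to punctured discs. The \emph{star} of $v$ is the part of $Y$ which retracts onto $v$ and its open edges. A star has the same prime-to-$p$ Galois covers and $\mathbb Z/\ell$-cohomology ($\ell\ne p$) as $Y_v$, and these covers are again stars. Connected prime-to-$p$ Galois covers of annuli are Kummer. For prime-to-$p$ covers and cohomology, removing a closed disc from a curve has the same effect as removing a point.
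\item[(B)] A cover of $\Aff_k$ lifts uniquely to a neighbourhood of the closed unit disc. A finite separable extension of $k((1/z))$ lifts uniquely to a sufficiently thin \emph{collar} $1<|z|<1+\eta$. These liftings are functorial and compatible.
\item[(C)] Covers can be glued along open sets. An analytic cover of $\PP\setminus B$ which extends to a finite map over $B$ is algebraic.
\end{enumerate}

\begin{lemma}\label{small}
Let $F/k((1/z))$ be Galois, with degree and breaks at most $d$. Suppose that some Galois cover of $\Aff_k$ has a tame extension of $F$ as its completion at $\infty$. Then there is such a cover of degree bounded in terms of $p$ and $d$.
\end{lemma}

\begin{proof}
The Katz--Gabber covers of the fields $F$ have bounded degree and genus. So they all occur as geometric fibres of a family of Galois covers of $\mathbb G_m$, over a scheme $S$ of finite type over $\mathbb F_p$. Let $F_x$ be the completion at $\infty$ of the fibre at $x$. Call $x$ \emph{good} if some Galois cover of $\Aff$ has completion $F_x(z^{1/j})$ with $p\nmid j$. By noetherian induction, it suffices to treat an irreducible closed subset $S'$ containing a good point $x$, and to bound the degree on a dense open part of $S'$.

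After enlarging $k$, choose a map $\operatorname{Spec}k[[\pi]]\to S'$ which takes the closed point to $x$ and the generic point to the generic point. Over $|z|\le1$ take the lift of the cover which makes $x$ good. Over $|z|>1$ take the generic fibre of the family, with $z^{1/j}$ adjoined. On a collar, every component of either cover is the lift of $F_x(z^{1/j})$. So suitable disjoint unions of copies of the two covers can be glued. The Galois closure of a component shows that the generic point of $S'$ is good. This cover spreads out, with constant degree, to the geometric points of a dense open subset.
\end{proof}

\section{The skeleton of a cover}

In this section $Y$ is a cover of a datum $\X$ over $K$, and $\chi(Y)<0$. The group $G$ acts on the skeleton of $Y$. No element reverses an edge, since an automorphism which reverses an annulus has a fixed point. The quotient $T$ is a tree in $X$ with one ray for each point of $B$, so it contains the convex hull of $B$. We use the same letter for a vertex of $T$ and a chosen vertex above it, and write $U_v\subseteq X$ for the image of the star.

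Let $D_v$ be the stabilizer of $v$, and let $Q_v$ be the kernel of its action on $Y_v$. Since $G$ acts freely on $Y$, the group $Q_v$ is a $p$-group and $D_v/Q_v$ acts freely on $Y_v$. The quotient $X_v$ is a punctured projective line. For a puncture $x$ of $X_v$, let $D_x^r$ be the preimage in $D_v$ of an upper ramification group at $x$. Put
$$e_v(f)=-f(Q_v)\chi(X_v)+\sum_x\int_0^\infty\bigl(f(Q_v)-f(D_x^r)\bigr)dr.$$
We call $v$ a \emph{tail} if $Q_v=1$ and $X_v=\Aff$. In that case $Y_v$ induces a $G$-cover of $\Aff_k$, of a tail type $\lambda_v$, and $e_v(f)=e(\lambda_v,f)$.

\begin{lemma}\label{size}
The number of vertices of $T$ and the breaks of the covers $Y_v\to X_v$ are bounded in terms of $n$ and $\mu(\X)$.
\end{lemma}

\begin{proof}
By (A) and the Riemann--Hurwitz formula,
\begin{equation}\label{euler}
|B|-2+\sum_b s(\lambda_b)=\sum_{v\in T}\frac1{|Q_v|}\Bigl(-\chi(X_v)+\sum_x s_x\Bigr),
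\end{equation}
where $s_x$ is the invariant $s$ of $Y_v\to X_v$ at $x$. The left side is at most $\mu(\X)$. Each term on the right is positive and has bounded denominator.
\end{proof}

Let $e$ be an edge of the skeleton of $Y$, with stabilizer $I_e$, and let $y$ be a coordinate on its annulus. For $1\ne g\in I_e$ the function $gy/y-1$ has no zeros. So it has a dominant monomial $\gamma_gy^{j}$, and
$$i(g)=-\log|gy/y-1|$$
is an affine function along $e$. Put $i(1)=\infty$. At each point of $e$, the sets $\{g: i(g)>r\}$ are subgroups. For $r=0$ we obtain $Q_e=O_p(I_e)$, and $I_e/Q_e$ is a cyclic $p'$-group. The functions $i(g)$ and $i(h)$ do not cross, since $i(gh)$ would then fail to be affine. So if $Q_e\ne1$, the non-trivial elements with the largest $i(g)$ form, together with $1$, a subgroup $Z_e$. Let $k_e$ be the subfield of $k$ generated by the residues of the ratios $\gamma_g/\gamma_h$ with $g,h\in Z_e^\#$.

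For an edge $e$ at $v$, let $n_e(g)$ be the slope of $i(g)$ away from $v$. If $g\in Q_e\setminus Q_v$, then $i(g)$ vanishes at $v$, and $n_e(g)$ is the lower break of $g$ at the puncture $e$ of $Y_v$.

If $g\in Q_v^\#$, then $g-1$, divided by a suitable constant, reduces to a non-zero rational vector field $\partial_g$ on $Y_v$. On a residue disc with coordinate $y$, the function $gy-y$ has no zeros. So $\partial_g$ has no zeros or poles on $Y_v$. At the puncture $e$ its order is $n_e(g)+1$. Hence
\begin{equation}\label{field}
\sum_e n_e(g)=\chi(Y_v)\qquad(g\in Q_v^\#).
\end{equation}

Suppose that $Q_v\ne1$. Let $Z_v$ consist of $1$ and the elements of $Q_v^\#$ with the largest $i(g)$ at $v$. It embeds in the additive group of vector fields, so it is elementary abelian. Put $m_e=\max\{n_e(g):g\in Z_v^\#\}$, and define the \emph{defect}
$$d_v=\frac1{|D_v|}\Bigl(\sum_e m_e-\chi(Y_v)\Bigr).$$
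If $Q_v=1$, put $Z_v=1$ and $d_v=0$.

\begin{lemma}\label{defect}
We have $d_v\ge0$, with equality if $|Z_v|\le p$. If $Q_v\ne1$ and $d_v=0$, then $Z_e=Z_v$ for all edges $e$ at $v$, and the field $k_e$ is the same for all of them.
\end{lemma}

\begin{proof}
By \eqref{field}, $|D_v|d_v=\sum_e(m_e-n_e(g))$ for each $g\in Z_v^\#$. This gives the first statement. If $d_v=0$, then $n_e(g)=m_e$ throughout, so $Z_e=Z_v$. The fields $\partial_g$ for $g\in Z_v^\#$ then have the same divisor, and so have constant ratios. These constants are the residues of $\gamma_g/\gamma_h$ on every edge at $v$.
\end{proof}

For a weight $f$, put $\varphi(A)=|A|(f(1)-f(A))$ and define a function on the skeleton by
$$\Phi_f=\int_0^\infty\varphi(\{g:i(g)>r\})\,dr.$$
It descends to $T$ and is affine on edges. We measure slopes in the metric of $X$, in which the image of an edge $e$ is $|I_e|$ times as long as $e$. By Herbrand's formula, the slope of $\Phi_f$ along the ray towards $b$ is $\sw_f(\lambda_b)$.

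\begin{lemma}\label{balance}
The sum of the slopes of $\Phi_f$ away from a vertex $v$ of $T$ is
$$f(1)\chi(X_v)+e_v(f)+(f(1)-\beta_{Z_v})d_v.$$
Consequently
\begin{equation}\label{global}
e(\X,f)=\sum_{v\in T}\bigl(e_v(f)+(f(1)-\beta_{Z_v})d_v\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $\kappa=f(1)-\beta_{Z_v}$. By Lemma~\ref{beta} and additivity on $[Z_v,Q_v]$, there is a function $a$ on $Q_v^\#$ such that
$$\varphi(A)=\kappa+\sum_{g\in A^\#}a(g)$$
for every non-trivial $A\le Q_v$ which contains or is contained in $Z_v$. Near $v$, each subgroup in the integral is trivial, is of this kind, or contains $Q_v$. Let $A_{e,j}$ be the preimage of the $j$th lower ramification group of $Y_v\to X_v$ at $e$. In the metric of $Y$, the slope along $e$ is then
$$\kappa m_e+\sum_{g\in Q_v^\#}a(g)n_e(g)+\sum_{j\ge1}\bigl(\varphi(A_{e,j})-\varphi(Q_v)\bigr),$$
where the first two terms are absent if $Q_v=1$.

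Sum over $e$. By \eqref{field}, the first two terms give $\kappa|D_v|d_v+\varphi(Q_v)\chi(Y_v)$. For the third, write
$$\varphi(A)-\varphi(Q_v)=|A|\bigl(f(Q_v)-f(A)\bigr)+(|A|-|Q_v|)\bigl(f(1)-f(Q_v)\bigr).$$
The first summands add up to $|D_v|(e_v(f)+f(Q_v)\chi(X_v))$. By Riemann--Hurwitz, the second summands and $\varphi(Q_v)\chi(Y_v)$ add up to $|D_v|(f(1)-f(Q_v))\chi(X_v)$. Dividing by $|D_v|$ gives the first claim. Now sum over $v$. The finite edges cancel and $\sum\chi(X_v)=2-|B|$, so \eqref{global} follows.
\end{proof}

Put $\delta=\Phi_{\mathbf1}$. Then $\delta\ge0$, and $\delta(v)>0$ exactly when $Q_v\ne1$.

\begin{lemma}\label{mass}
Orient an edge of $T$.
\begin{enumerate}
\item If exactly one point $b$ of $B$ lies ahead, the slope of $\delta$ is at most $\sigma(\lambda_b)$. If no point of $B$ lies ahead, the slope is negative.
\item Suppose that $|B|=1$ or that $\delta>0$ on the convex hull of $B$. Then every vertex with $Q_v=1$ is a tail, and
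$$\mu(\X)=\sum_{\text{tails}}\ep(\lambda_v)+\sum_{v\in T}d_v.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $f=\mathbf1$, let $\mu_v$ be the term of $v$ in \eqref{global}. If $Q_v\ne1$, then $\mu_v=d_v\ge0$. If $Q_v=1$, then $\mu_v$ is at least the positive term of $v$ in \eqref{euler}. Summing Lemma~\ref{balance} over the vertices ahead shows that the slope is
$$\sum_{b\text{ ahead}}(\sigma(\lambda_b)+1)-1-\sum_{v\text{ ahead}}\mu_v.$$
This proves (i). If $\delta(v)=0$, then no slope away from $v$ is negative, so every edge at $v$ leads to a point of $B$. Under the hypothesis of (ii) there is only one such edge. The formula is now \eqref{global}.
\end{proof}

We call $Y$ \emph{broken} if it satisfies the hypothesis of (ii) and $T$ has a vertex which is not a tail.

We need two remarks about rays. If $K$ has characteristic $p$ and $\lambda_b$ is defined over $k$ in a local coordinate $u$, then the whole local extension is defined over $k$. So we may take $\gamma_g=c_g\in k$, and on the ray
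\begin{equation}\label{ray}
\delta=-\sigma(\lambda_b)\log|u|.
\end{equation}
If $K$ has characteristic $0$ and the monodromy at $b$ has order divisible by $p$, then $\delta$ is a positive constant on the ray. Suppose that this holds for every $b$ and that the points of $B$ have distinct reductions. Then $\delta>0$ on the convex hull of $B$, by Lemma~\ref{mass}(i).

\section{Counting covers}

We keep the notation of Section~3. Let $U$ be a connected union of sets $U_v$, or the punctured disc of a ray. Suppose that, over $U$, the cover $Y$ is induced from an $H$-cover $Y_H$, and let $V$ be mild in $H$. A \emph{$V$-twist} is an $H$-cover together with an isomorphism between its quotient by $V$ and $Y_H/V$. By Sylow's theorem, twisting does not change the restriction of the monodromy to a pro-$p$ subgroup, up to conjugacy. In particular, it preserves types. Near a point of $B$ a twist is trivialized by a Kummer cover of $Y_H$, so it extends to a finite map.

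\begin{lemma}\label{twist}
Fix $V$-twists on annuli at some, but not all, of the ends of $U$, each annulus lying along an edge of $T$. The $V$-twists on $U$, equipped with isomorphisms to the given ones on these annuli, have mass $\exp\sum_{v\in U}e_v(f_V)$.
\end{lemma}

\begin{proof}
Let $M\le V$ be a minimal normal subgroup of $H$. By induction, it suffices to show that the lifts to $H$ of a solution modulo $M$ have mass $\exp\sum e_v(f_M)$.

Suppose that $M$ is non-abelian. Lifting from $H/M$ to $H$ is then the same as lifting from $H/MC_H(M)$ to the $p'$-group $H/C_H(M)$. The prime-to-$p$ fundamental group of $U$ is free on loops around all the ends but one, and we may omit an end at which nothing is prescribed. So the mass is $|M|^{-\chi(U)}$. This is the required value, as $f_M$ is constant.

Suppose that $M$ is an elementary abelian $\ell$-group. The solution modulo $M$ makes it a local system $\mathcal M$ on $U$. Let $U'$ be the union of the given annuli. The obstruction to lifting lies in $H^2(U,U';\mathcal M)$. This functor of $\mathcal M$ is right exact, and $\mathcal M$ is a quotient of the direct image of a constant sheaf on a cover of $U$. Every component of that cover has an end not lying over $U'$, so its relative $H^2$ vanishes, as it does for a punctured curve. Hence $H^2(U,U';\mathcal M)=0$. The mass is therefore
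$$|H^1(U,U';\mathcal M)|/|H^0(U,U';\mathcal M)|=\ell^{-\chi(U,\mathcal M)},$$
because annuli have Euler characteristic $0$.

The sheaf $\mathcal M$ is trivialized by a prime-to-$p$ Galois cover of $Y_H$. So (A) and the Mayer--Vietoris sequence give $\chi(U,\mathcal M)=\sum_v\chi(X_v,\mathcal M^{Q_v})$. By the Grothendieck--Ogg--Shafarevich formula \cite{Ra1}, the term of $v$ is the rank times $\chi(X_v)$, minus the Swan conductors. It depends only on the dimensions of the fixed spaces of $p$-subgroups, which twisting does not change. It therefore equals $-e_v(f_M)/\log\ell$.
\end{proof}

\begin{proposition}\label{upper}
The mass of a non-empty set $\mathcal C$ of broken covers of $\X$ is at most
$$C\exp(e(\X,\omega))\ \max_{Y\in\mathcal C}\prod_{\text{tails $v$ of $Y$}}\nu(\lambda_v),$$
where $C$ is bounded in terms of $n$ and $\mu(\X)$.
\end{proposition}

\begin{proof}
We first attach to each $Y\in\mathcal C$ a cover $Y^*$ of $X$ of bounded degree.

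If $Q_v\neq1$, let $W_v\to U_v$ be the quotient of the star of $v$ by $D_v\cap\theta(Q_v)$. If $v$ is a tail, with edge $e$, apply Lemma~\ref{small} to the local extension with group $I_e/O_{p'}(I_e)$. Let $W_v$ be the lift of the resulting cover. In this case we shrink $U_v$ to a small neighbourhood of its closed disc. Each $W_v$ has bounded degree, and its reduction has negative and bounded Euler characteristic.

For a finite edge $e$ of $T$, let $A_e$ be the quotient by $O_{p'}(I_e)$ of an annulus of $Y$ over $e$. If $e$ is an edge at $v$, the annuli of $W_v$ over $e$ are Kummer covers of $A_e$, all of the same degree. We now make these degrees agree on the two sides of each edge.

Replace each $W_v$ by its maximal abelian cover of exponent $2$. The group of this cover is not cyclic, so there are now at least two annuli over each edge. Let $m_{v,e}$ be their degree over $A_e$, and let $m^*$ be the product of all these numbers. The only relation between the loops around the punctures in first homology is that their sum is zero. So $W_v$ has an abelian $p'$-cover of bounded degree with index exactly $m^*/m_{v,e}$ along every annulus over $e$, for all $e$ at once. Pass to this cover. All the annuli over a given edge are now isomorphic. Take disjoint copies to make the degrees equal, and glue. This defines $Y^*$.

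By Lemma~\ref{finite}, there are boundedly many possibilities for $Y^*$. The tree $T$, with its vertices, is the image of the skeleton of $Y^*$. The wild ramification of $Y^*$ at a tail $v$ determines the kernel of $\lambda_v$. At any other vertex, $Y$ is induced from an $N_G(Q_v)$-cover of $U_v$ whose quotient by $\theta(Q_v)$ is trivialized by $Y^*$. So $\mathcal C$ falls into boundedly many classes, on each of which $T$, the types $\lambda_v$, the groups $Q_v$ and these quotient covers are constant.

Consider one class, and root $T$ at a point of $B$. We build its members from the leaves towards the root. By (B), a tail $v$ contributes mass at most $\#\lambda_v=\nu(\lambda_v)\exp e_v(\omega)$.

At any other vertex $v$, the cover of $U_v$ is induced from a $\theta(Q_v)$-twist, and its restrictions to the annuli leading away from the root are already chosen. A $G$-cover of such an annulus is induced from a twist in boundedly many ways. Indeed, the reduction to $N_G(Q_v)$ is determined by a subgroup of the Sylow $p$-subgroup of the monodromy group, and $|N_G(Q_v):\theta(Q_v)|$ is bounded. By Lemma~\ref{twist}, the vertex therefore multiplies the mass by at most $C\exp e_v(f_{\theta(Q_v)})$. By Lemmas~\ref{weight} and \ref{size}, this is at most $C\exp e_v(\omega)$.

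Finally, $\omega(1)\ge\beta_{Z_v}$ for all $v$, so \eqref{global} gives $\sum e_v(\omega)\le e(\X,\omega)$.
\end{proof}

For the lower bound, let $\lambda$ be a tail type with top group $Z$, and put $H=N_G(Z)$. A cover of $\Aff_k$ of type $\lambda$ has a canonical reduction to $H$ at $\infty$, namely the one whose top group is $Z$.

\begin{proposition}\label{lower}
There is a cover $\tau$ of $\Aff_k$ of type $\lambda$ with the following property. Suppose that a datum $\X$ over $K$ has a cover $Y$ such that
\begin{enumerate}
\item $Y$ is the lift of $\tau$ over each of $q\ge1$ disjoint closed discs in $X$;
\item over the complement $U$ of these discs, $Y$ is induced from an $H$-cover which extends the canonical reductions on the collars;
\item every non-trivial wild ramification group of this $H$-cover at a point of $B$ contains $Z$; and
\item $\mu(\X)=q\,\ep(\lambda)$.
\end{enumerate}
Then $\nu(\lambda)^q\le C\nu(\X)$, with $C$ bounded in terms of $n$, $q$ and $\sigma(\lambda)$.
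\end{proposition}

\begin{proof}
Put $V=\theta(Z)$. The tame quotient of $\Gamma$ is procyclic, so the covers of type $\lambda$ give at most $|H:V|$ different $H/V$-torsors at $\infty$. Choose $\tau$ in the class of largest mass. Let $\mathcal A$ be the groupoid of covers of type $\lambda$ equipped with an isomorphism between their $H/V$-torsor and that of $\tau$. Its mass $a$ is at least $\#\lambda/|H:V|$.

Choose an object of $\mathcal A$ for each disc. These objects give $V$-twists on the collars, which we extend over $U$ and glue. By Lemma~\ref{twist}, the resulting groupoid has mass $a^q\exp\sum_{v\in U}e_v(f_V)$. Each object gives a cover of $\X$. A cover arises in at most $|H:V|$ ways, since its reduction to $H$ on $U$ is determined on one collar. Summing Lemma~\ref{balance} for $f_V$ over the vertices in $U$ gives
$$\sum_{v\in U}e_v(f_V)=e(\X,f_V)-q\,e(\lambda,f_V).$$

On $p$-subgroups of $H$ which contain $Z$, the difference $\omega-f_V$ is bounded. So, by (iii),
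$$e(\X,\omega)-e(\X,f_V)=\mu(\X)\bigl(\omega(1)-f_V(1)\bigr)$$
up to a bounded error, and the same holds with $\lambda$ in place of $\X$. By (iv), the sum $\sum e_v(f_V)$ is therefore within bounded distance of $e(\X,\omega)-q\,e(\lambda,\omega)$. The result follows.
\end{proof}

\section{Deforming the tails}

In this section $\lambda$ is a tail type over $k$, with top group $Z$, and $\tau$ is the cover given by Proposition~\ref{lower}. We write $L:\Gamma\to I$ for its local monodromy, and put $\sigma=\sigma(\lambda)$ and $\ep=\ep(\lambda)$. Constants may depend on $\sigma$. The field $K$ is the completed algebraic closure of $k((\pi))$. Over $|z|>1$, the constant cover $\tau_K$ is induced from an $I$-cover. The tail types that we produce may be defined over extensions of $k$, and an empty product is $1$.

\begin{lemma}\label{break}
If $\lambda$ is not reduced, then there are tail types $\lambda_j$ with
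$$\sum\ep(\lambda_j)\le\ep,\qquad s(\lambda_j)<s(\lambda),\qquad\nu(\lambda)\le C\prod\nu(\lambda_j).$$
\end{lemma}

\begin{proof}
Choose a non-zero invariant term $az^\alpha$ with $\alpha\in J$ and $\alpha\le1$. For $t$ transcendental over $k$, let $L_t$ be the twist of $L$ by $taz^\alpha$, and let $\lambda_t$ be its type. As $\alpha<\sigma$, it has the same ramification groups as $\lambda$.

First take $t=\pi$, and twist $\tau_K$ over $|z|>1$. On a thin collar $|\pi z^\alpha|<1$, so the twist is trivial there and we can glue back the unit disc. Proposition~\ref{lower} gives $\nu(\lambda)\le C\nu(\lambda_t)$.

By Lemma~\ref{finite}, we may instead compute $\nu(\lambda_t)$ with $t=\pi^{-1}$. We claim that every cover is then broken. If so, the lemma follows from Proposition~\ref{upper}, Lemma~\ref{mass}(ii) and \eqref{euler}.

Suppose that some cover is not broken. Then $T$ has one vertex, which is a tail. So there is a coordinate $z'$, with $z=a'z'+b$, in which the cover has a smooth model, finite over $\PP_R$ and \'etale over $\Aff_R$. Completing along a point over $\infty$ shows that the torsor $L_t(a'z'+b)$ over $K((z'^{-1/m}))$ is integral. It also shows that the coefficients $c_g$ are units, because $i(g)=0$ at the vertex. By Lemma~\ref{norm}, the coefficients for the quotient by $Z$ are units too.

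This quotient is wildly ramified, as $\lambda$ is not reduced. It is also defined over $k$ in the coordinate $z$. Changing from $z$ to $z'$ multiplies the absolute values of its coefficients by non-zero powers of $|a'|$. Hence $|a'|=1$, and we may take $a'=1$.

If $|b|\le1$, then $L_t$ and $L$ are both integral. This is impossible, since they differ by $taz^\alpha$. So $|b|>1$. Now Lemma~\ref{translate}, applied to the quotient by $Z$, shows that $\lambda$ is reduced, a contradiction.
\end{proof}

The next lemma is the point at which the non-cyclic Sylow subgroup is used. Put $\sigma_1=\sigma_0+p$.

\begin{lemma}\label{split}
If $\lambda$ is reduced and $\sigma>\sigma_1$, then there are tail types $\lambda_j$ with
$$\sum\ep(\lambda_j)\le\ep-1/\Delta,\qquad\nu(\lambda)\le C\prod\nu(\lambda_j).$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lift}, $L$ is the twist of $L_0$ by a normal form $h$. The leading exponent of $h$ is $\sigma$, and its leading coefficient lies in $Z'\otimes k$ for no $Z'<Z$. Twist $\tau_K$ over $|z|>1$ by
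$$\frac{h}{(1-\pi z)^p}-h.$$
This twist is trivial on a thin collar, so we can glue back the unit disc. At $\infty$ we now have the twist of $L_0$ by a normal form with leading exponent $\sigma-p>\sigma_0$. Its leading coefficient is a multiple of that of $h$. So the last break is $\sigma-p$ and the top group is still $Z$.

There is a new branch point $z_1=\pi^{-1}$. On a small disc around it, the cover is induced from a $Z$-cover whose normal form has degree at most $p-1$ in $(z-z_1)^{-1}$. Both types are defined over the algebraic closure $k_1$ of $k(\pi)$.

Put $E=Z$ if $|Z|>p$. Otherwise let $E\ge Z$ be elementary abelian of order $p^2$. Twist the cover on the small disc by a polynomial in $(z-z_1)^{-1}$ of degree $p-1$, with very small coefficients in $E\otimes K$. This twist is trivial near the boundary of the disc, so again we can glue. We choose it so that the normal form at $z_1$ becomes
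$$\sum_{j=1}^{p-1}a_j(z-z_1)^{-j},$$
where the coordinates of the $a_j\in E\otimes K$ are algebraically independent over $k_1$. The ramification groups at $z_1$ equal $E$ up to the break $p-1$. The resulting datum $\X$ has
$$\mu(\X)=(\sigma-p)+(p-1)=\ep.$$
So Proposition~\ref{lower} gives $\nu(\lambda)\le C\nu(\X)$.

We now compute $\nu(\X)$ with a different valuation. Let $k_2$ be the algebraic closure of the field generated over $k_1$ by the coordinates of the $a_j$. Embed that field in $k_2((\varpi))$ by fixing $k_1$ and sending $a_j$ to $\varpi^{-j}a_j$. The type at $\infty$ is then constant in the coordinate $1/z$, and the type at $z_1$ is constant in the coordinate $u=\varpi(z-z_1)$.

Let $Y$ be any cover of $\X$. By \eqref{ray} and Lemma~\ref{mass}(i), at the point of radius $r$ on the line from $z_1$ to $\infty$ we have
$$\delta\ge\max\bigl\{(\sigma-p)\log r,\ -(p-1)\log(|\varpi|r)\bigr\}>0.$$
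So $Y$ is broken.

We claim that some defect is positive. Otherwise, lift this line to the skeleton of $Y$. By Lemma~\ref{defect}, its two rays have the same field $k_e$. The ray over $\infty$ shows that $k_e\subseteq k_1$.

Consider the ray over $z_1$. A tame extension does not change the ratios $c_g/c_{g'}$, so we may compute them in the extension with group $E$. Let $\psi:E\to\mathbb F_p$ be a non-zero homomorphism with kernel $N$, and let $g\in E\setminus N$. The fixed field of $N$ is generated by a solution of $x^p-x=\psi(a_{p-1})u^{1-p}+\cdots$. With the uniformizers of Lemma~\ref{norm}, normalized so that $y'^p=u+\cdots$, we have $x=\psi(a_{p-1})^{1/p}y'^{1-p}+\cdots$. Since $gx-x=\psi(g)$, that lemma gives
$$\psi(a_{p-1})^{1/p}\prod_{g'\in gN}c_{g'}=\psi(g).$$
Hence $k_e$ contains $\psi(a_{p-1})/\psi'(a_{p-1})$ for any two non-zero homomorphisms $\psi$ and $\psi'$. As $E$ is not cyclic, one of these ratios is transcendental over $k_1$. This contradiction proves the claim.

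By Lemma~\ref{mass}(ii), the tails of every $Y$ satisfy $\sum\ep(\lambda_v)<\ep$. Both sides lie in $\Delta^{-1}\mathbb Z$, and Proposition~\ref{upper} completes the proof.
\end{proof}

\begin{lemma}\label{pack}
If $\lambda$ is reduced and $q$ is a power of $p$, then there is a reduced tail type $\lambda'$ with $\ep(\lambda')=q\ep$ and $\nu(\lambda)^q\le C\nu(\lambda')$. Here $C$ may also depend on $q$.
\end{lemma}

\begin{proof}
Pull $\tau_K$ back along $z\mapsto(z^q-z)/\pi$. The preimage of the unit disc consists of $q$ discs, each mapped isomorphically. Outside them, the cover is induced from an $I$-cover. At $\infty$ the map is Galois with the single break $1$. So the type $\lambda'$ of the pullback satisfies $(\lambda')^{1+q(r-1)}=\lambda^r$ for $r>1$. Thus $\lambda'$ is reduced, has top group $Z$, and has $\ep(\lambda')=q\ep$. By \eqref{euler} it is a tail type. Now apply Proposition~\ref{lower}.
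\end{proof}

\begin{proposition}\label{tails}
For every tail type $\lambda$, the number $\nu(\lambda)$ is bounded in terms of $n$ and $\sigma(\lambda)$.
\end{proposition}

\begin{proof}
Let $\Theta\ge0$ be least such that $\log\nu(\lambda)\le\Theta\,\ep(\lambda)$ for all reduced tail types with $\sigma(\lambda)\le\sigma_1$, over all fields $k$. It is finite by Lemma~\ref{finite}, although at this stage it may depend on $G$. We claim that every tail type satisfies
\begin{equation}\label{all}
\log\nu(\lambda)\le\Theta\,\ep(\lambda)+C,
\end{equation}
with $C$ bounded in terms of $n$ and $\sigma(\lambda)$.

Use induction on the pair $(\ep(\lambda),s(\lambda))$, ordered lexicographically. Only boundedly many pairs lie below a given one. If $\lambda$ is not covered by the definition of $\Theta$, then Lemma~\ref{break} or Lemma~\ref{split} applies. It gives at most $\Delta\ep(\lambda)$ types $\lambda_j$, each with a smaller pair, and $\sum\ep(\lambda_j)\le\ep(\lambda)$. This proves \eqref{all}.

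It remains to bound $\Theta$. Let $q$ be the least power of $p$ with $q>\Delta\sigma_1$. Let $\lambda$ be a reduced tail type with $\sigma(\lambda)\le\sigma_1$, and put $\ep=\ep(\lambda)$. The type $\lambda'$ of Lemma~\ref{pack} satisfies the hypothesis of Lemma~\ref{split}. These two lemmas and \eqref{all} give
$$q\log\nu(\lambda)\le\Theta\,(q\ep-1/\Delta)+C,$$
where $C$ depends only on $n$. Divide by $q\ep$, use $1/\Delta\le\ep\le\sigma_1$, and take the supremum over $\lambda$. We obtain
$$\Theta\le\Theta\Bigl(1-\frac1{q\Delta\sigma_1}\Bigr)+C\Delta.$$
Hence $\Theta$ is bounded.
\end{proof}

\section{Proof of Theorem~\ref{MT}}

In this section $K=\mathbb C_p$. By the Riemann existence theorem, $G$-covers of $\PP\setminus B$ correspond to $|B|$-tuples in $G$ with product $1$, up to conjugacy. Each tuple contributes $1/|G|$ to the mass.

\begin{proof}[Proof of Theorem~{\rm\ref{MT}}]
Let $\Sigma$ be the set of elements of $G$ of order divisible by $p$, and let $x$ have order $p$. The set $\Sigma$ contains $|G:C_G(x)|$ disjoint conjugates of $x\,\theta(\langle x\rangle)$, so $|\Sigma|\ge|G|/C$. By the Cauchy--Schwarz inequality, at least $|\Sigma|^4/|G|$ quadruples in $\Sigma$ have product $1$.

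Let $B$ consist of four points with distinct reductions. The corresponding covers have mass at least $|G|^2/C$. They are broken, by the last paragraph of Section~3. Here $\mu(\X)=2$ and $e(\X,\omega)=2\omega(1)$. By Lemma~\ref{mass}(ii), each cover has at most $2\Delta$ tails, all with $\sigma\le3$. Propositions~\ref{upper} and \ref{tails} now give
$$|G|^2\le C\exp(2\omega(1)).$$
By Lemma~\ref{weight}, $|G|\le C\,w(G)$.

Now suppose that $G$ has a non-cyclic Sylow $p$-subgroup $P$, and that elements of order $p$ have soluble centralizers. Since $|N_G(A):C_G(A)|\le|P|!$ for each $p$-subgroup $A$, the group $G$ is a $(p,|P|!)$-group. So it remains to prove the lower bound. Choose $E$ with $\beta_E=\omega(1)$. Let $Y$ be induced from the connected $E$-cover of $\PP\setminus\{0,1,\infty\}$. Again $\delta>0$ on the convex hull, and now $\mu(\X)=1$.

The groups $Z_e$ on the rays over $0$ and $1$ are different subgroups of $E$. So some defect is positive, by Lemma~\ref{defect}. A tail would have an abelian group, and hence $\ep\ge1$ by the Hasse--Arf theorem. By Lemma~\ref{mass}(ii), there are therefore no tails, and every $Q_v$ is non-trivial. A positive defect occurs only where $Z_v=E$. So \eqref{global} gives $\sum_v e_v(\omega)=\omega(1)$.

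Over each $U_v$, regard $Y$ as induced from $\theta(Q_v)E$, and twist it by $\theta(Q_v)$. On the annulus of an edge $e$ at $v$, these twists are equivalent to the twists by $C_{\theta(Q_v)}(Q_e)$. This follows from Sylow's theorem, since the monodromy of a twist factors through the direct product of $Q_e$ and a cyclic $p'$-group. As $C_G(Q_v)$ is soluble, we have $O_{p'}(C_G(Q_e))\le O_{p'}(C_G(Q_v))$. Hence $C_{\theta(Q_v)}(Q_e)=\theta(Q_e)$, which is the same group at both ends of $e$.

We can therefore glue twists from the leaves of $T$ towards one of the rays. By Lemma~\ref{twist}, the total mass is
$$\exp\sum_v e_v(f_{\theta(Q_v)})\ge C^{-1}\exp\omega(1).$$
Each $G$-cover arises in boundedly many ways. Indeed, its reduction to $\theta(Q_v)E$ on $U_v$ refines the reduction to $N_G(Q_v)$ determined by the inertia group at $v$, and the index between these groups is bounded. The mass of all $G$-covers of $\PP\setminus\{0,1,\infty\}$ is $|G|$. Hence $w(G)\le C|G|$.
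\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{strong}}]
In (i), every $p$-local subgroup of $G$ is conjugate to a subgroup of $H$. So $G$ is a $(p,n)$-group with $n=\max\{|P|,m\}$. By Lemma~\ref{mild}, $H$ has a mild subgroup $V$ of bounded index. Choose $E\le H$ attaining $w(G)$. The centralizers of $E$ and of the $E_i$ lie in $H$, and $f_V$ is additive on $[1,E]$. Therefore
$$w(G)\le C\,\frac{\prod_i|C_V(E_i)|}{|C_V(E)|^p}=C|V|.$$
Theorem~\ref{MT} now bounds $|G:V|$, and hence $|G:H|$.

In (ii), either $P$ is normal or $H=N_G(P)$ is strongly $p$-embedded with $O^{p'}(H)=P$. So (ii) follows from (i). Finally, a simple group acts faithfully on the cosets of $H$.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{Ngp}}]
Choose $E\le P$ attaining $w(G)$, and an elementary abelian subgroup $A>E$ of order $p^3$. Since the centralizers are soluble, $a\mapsto O_{p'}(C_G(a))$ is a soluble $A$-signalizer functor. By Glauberman's theorem \cite{Gl}, there is a soluble $A$-invariant $p'$-subgroup $V$ with $C_V(a)=O_{p'}(C_G(a))$ for all $a\in A^\#$. The Brauer--Wielandt formula gives $w(G)\le C|V|$. So $|G:V|$ is bounded, by Theorem~\ref{MT}. The core of $V$ lies in $O_{p'}(G)=1$, and hence $|G|$ is bounded.
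\end{proof}

\end{document}
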